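# Minimal triangulations of solid tori and of almost all lens spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Jaco–Rubinstein conjecture that minimal layered solid tori have the fewest tetrahedra among all triangulations with the same boundary. We also prove the Matveev–Jaco–Rubinstein formula for the complexity of $L(p,q)$ for every prime $p\ge5$, and for a set of pairs $(p,q)$ of density one.

## 1. Results

Triangulations are collections of tetrahedra with face pairings, and $c(M)$ is the least number of tetrahedra in a triangulation of $M$.

For coprime $0<q<p$, run the subtractive Euclidean algorithm on $(p,q)$: record the smaller entry, subtract it from the other, and stop when an entry is $0$. Call the recorded numbers $r_1,\dots,r_S$. For example, $(5,2)$ gives $2,2,1,1$. The length $S=S(p,q)$ is the sum of the partial quotients of $p/q$.

Layered triangulations give $c(L(p,q))\le S(p,q)-3$ for $p\ge4$. Matveev [M] and Jaco–Rubinstein [JR2] conjectured equality. Jaco and Rubinstein made the companion conjecture for solid tori [JR2, §4.2], which is still cited as open in [LS].

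**Previous results.** Beyond finite censuses, the lens space conjecture was known for:

- some special families of even order, including $L(2n,1)$, by Jaco, Rubinstein, Tillmann and Spreer [JRT1, JRT2, JRST];
- $L(3n,1)$, by Hobkirk and Spreer [HS].

Cha [C] gave a linear lower bound for $L(p,1)$. Lackenby and Purcell [LP] proved $c(L(p,q))\ge kS(p,q)$ for a small universal constant $k>0$. The solid torus conjecture was known for special families, such as $\{1,k+1,k+2\}$ [JRT1].

**Theorem 1.** *Let $0<a<a'$ be coprime. Consider the one-vertex triangulation of the boundary of a solid torus whose edges meet the meridian $a$, $a'$ and $a+a'$ times. Every triangulation of the solid torus extending it has at least $S(a',a)-1$ tetrahedra, the number in the minimal layered extension.*

**Theorem 2.** *Let $N=\ell^k>1$ divide $p$, where $\ell\ge5$ is prime. Then*
$$c(L(p,q))\ \ge\ \#\{i: N\nmid r_i\}-3 .$$

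**Corollary 3.** *The equality $c(L(p,q))=S(p,q)-3$ holds:*

1. *for all $q$, if $p$ has a prime-power factor $N\ge\sqrt p$ coprime to $6$, and in particular if $p\ge5$ is prime;*
2. *for $q=1$ and all $p\ge 4$;*
3. *for a proportion of the coprime pairs $0<q<p\le X$ that tends to $1$ as $X\to\infty$.*

We do not settle the remaining lens spaces, or the uniqueness of minimal triangulations.

**Method.** Martelli and Petronio [MP] cut a skeleton along trivalent graphs with two vertices, that is, along two-edge cuts of the dual graph. This reduces an additive count to indecomposable pieces. We apply that idea in Section 6 to a different additive quantity, which bounds the average genus of certain knots built from the triangulation. Heegaard Floer correction terms bound the same average from below.

The folded surfaces we start from go back to Turaev [T] and, in triangulations, to Hobkirk [H]. Discharging on homologically trivial edges appears in [JRT1, HS].

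## 2. Tools and the main inequality

For an oriented rational homology sphere $M$ and $x\in H^2(M;\mathbb Z)$, put
$$D(x)=\max_{\mathfrak s}\big(d(M,\mathfrak s+x)-d(M,\mathfrak s)\big),$$
where $d$ is the correction term. Conjugation symmetry gives $D(-x)=D(x)$. We use four published results.

**(F1)** [JR1, Theorem 6.1, Corollary 5.4, Proposition 6.3; see also JRT1, §§2–3]. Let $M$ be closed, orientable, irreducible, and not $S^3$, $\mathbb{RP}^3$, $L(3,1)$ or $L(4,1)$. A minimal triangulation of $M$ has one vertex and no edge of degree at most $2$. No face is a cone, meaning a face with two edges folded together about their common vertex.

**(F2)** [NW, Theorem 1.1]. Let $F$ be a connected oriented surface properly embedded in the exterior of a knot $K\subset M$. Suppose $\partial F$ consists of coherently oriented curves running $m>0$ times along $K$ in total. Then $D(\mathrm{PD}[K])\le1-\chi(F)/m$.

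**(F3)** [OS, Theorem 9.6]. If $M$ bounds a smooth negative definite $W$, then $c_1(\mathfrak t)^2+b_2(W)\le4d(M,\mathfrak t|_M)$ for every $\mathrm{Spin}^c$ structure $\mathfrak t$ on $W$. Reversing the orientation of $M$ negates $d$.

**(F4)** [JR2; JRT1, §2.3]. Take a solid torus with boundary numbers $\{a,a',a+a'\}$. Layering a tetrahedron on the edge $a'$ gives boundary numbers $\{a,a+a',2a+a'\}$. Folding the boundary along that edge gives $L(2a+a',a)$.

From now on, $M$ is closed, oriented and irreducible, and $H_1(M)$ is finite cyclic of order divisible by $N=\ell^k>1$, with $\ell\ge5$ prime. Fix a surjection $\varphi:H_1(M)\to\mathbb Z/N$. For $j\in\mathbb Z/N$, let $x_j\in H^2(M;\mathbb Z)$ be the Chern class of the flat line bundle with holonomy $e^{2\pi i j\varphi/N}$. The map $j\mapsto x_j$ is an injective homomorphism.

Choose $j$ at random, giving relative weight $1$ to units and $1-1/\ell$ to non-units. Write $\mathbb E$ for expectation.

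**Theorem 4.** $\;6\,\mathbb E\,D(x_j)\le c(M)+3$.

Let $\|\theta\|$ be the distance from $\theta$ to $\mathbb Z$, and put $Q(\theta)=\|\theta\|(1-\|\theta\|)$. The weights are chosen to make the next lemma exact.

**Lemma 5.** *For every nonzero $g\in\mathbb Z/N$, $\;\mathbb E\|jg/N\|=\frac14$ and $\mathbb E\,Q(jg/N)=\frac16$.*

*Proof.* We have $\mathbb E=(\mathbb A-\ell^{-2}\mathbb A')/(1-\ell^{-2})$, where $\mathbb A$ and $\mathbb A'$ are the uniform averages over all $j$ and over the multiples of $\ell$. Let $g$ have order $m$, which is odd. Then $\mathbb A$ gives $\frac14(1-m^{-2})$ and $\frac16(1-m^{-2})$ for the two functions. The average $\mathbb A'$ gives the same expressions with $m/\ell$ in place of $m$. The terms in $m^{-2}$ cancel. ∎

## 3. Theorem 4 implies the other results

The next proof is a lattice gluing argument in the spirit of Greene [G].

**Lemma 6.** *There is a generator $x$ of $H^2(L(p,q);\mathbb Z)$ with $D(mx)\ge\sum_iQ(mr_i/p)$ for all $m\in\mathbb Z$.*

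*Proof.* Blow up $\mathbb C^2$ torically $S$ times, inserting the mediants along the Stern–Brocot path from the rays $(1,0),(0,1)$ to the ray $(p,q)$. The curve $t\mapsto(t^p,t^q)$ has multiplicity $r_i$ at the $i$-th centre. Its strict transform meets only the last exceptional curve.

Deleting that last curve splits the chain of exceptional curves into subchains $\mathcal C_1$ and $\mathcal C_2$, the second possibly empty. The chain $\mathcal C_1$ lies between the rays $(0,1)$ and $(p,q)$, and has the first exceptional curve at one end. Its neighbourhood $W_1$ has boundary $L=\pm L(p,q)$. The orientation does not affect $D$. Closing up with a ball gives $\#^S\overline{\mathbb{CP}}{}^2=W_1\cup_LW_2$, with both pieces negative definite.

Use the negative of the intersection form, with its orthonormal basis $e_1,\dots,e_S$ of exceptional classes. The vector $r=\sum r_ie_i$ is orthogonal to $\mathcal C_1$ and $\mathcal C_2$. Also $r\cdot e_1=q$, and $r\cdot r=pq$ because squares of sides $r_i$ tile a $p\times q$ rectangle.

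Hence $\xi=e_1-r/p$ is orthogonal to $r$ and to $\mathcal C_2$. By dimension, it lies in the rational span of $\mathcal C_1$. It pairs to $1$ with the first curve of $\mathcal C_1$ and to $0$ with the others. So $\xi\in H^2(W_1;\mathbb Z)$, and $\xi$ restricts to a generator $x$ on $L$.

Choose $\mathfrak t$ on the closed manifold so that the odd coordinates $z_i$ of $c_1(\mathfrak t)$ satisfy $|z_i+2m\xi_i|\le1$. Put $\mathfrak s=\mathfrak t|_L$. Apply (F3) to $(W_1,\mathfrak t+m\xi)$ and to $(W_2,\mathfrak t)$, and add:
$$4d(L,\mathfrak s+mx)-4d(L,\mathfrak s)\ge\sum_i\big(1-(z_i+2m\xi_i)^2\big)=4\sum_iQ(mr_i/p).\qquad∎$$

*Proof of Theorem 2.* We have $x_j=ju(p/N)x$ for some unit $u$ modulo $N$. Lemmas 5 and 6 give $6\,\mathbb E D(x_j)\ge\#\{i:N\nmid r_i\}$. Apply Theorem 4. ∎

*Proof of Theorem 1.* Take an extension with $n$ tetrahedra. By Dirichlet's theorem, choose $m\ge0$ such that $p=a'+(m+2)a$ is a prime at least $5$. Layer $m$ times and fold, as in (F4). This triangulates $L(p,a)$ with $n+m$ tetrahedra. Theorem 2 with $N=p$ gives
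$$n+m\ge S(p,a)-3=S(a',a)+m-1.\qquad∎$$

*Proof of Corollary 3.* For each $r_i$, the Euclidean algorithm supplies $u\ge1$ with $r_i\equiv\pm uq\pmod p$ and $r_iu<p$. If $N\mid r_i$, then $N\mid u$, so $N^2<p$. This proves (1).

For (2), all the $r_i$ equal $1$. Theorem 2 applies when $p$ has a prime factor at least $5$, and [JRT1, HS] cover the other $p$.

For (3), suppose $N\mid r_i$, and write $r_i=Nr'$ and $u=Nu'$. Then $r'u'\le p/N^2$ and $r'\equiv\pm u'q\pmod{p/N}$. For given $r'$, $u'$ and sign, this has at most $N\gcd(r',u')$ solutions $q$ modulo $p$. So the number of $q$ for which $N$ divides some $r_i$ is at most
$$2N\sum_{r'u'\le p/N^2}\gcd(r',u')\le\frac{2p}N(1+\log p)^2 .$$
All but $o(X)$ integers $p\le X$ have a prime factor exceeding $(\log X)^3$. Take $N$ to be that prime. ∎

The rest of the paper proves Theorem 4.

## 4. Heights and levels

Let $\mathcal T$ be a minimal triangulation of $M$, with $n$ tetrahedra. It has one vertex and $n+1$ edges. Its *dual graph* has a node for each tetrahedron and an edge for each face.

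**Lemma 7.** *If $\psi:H_1(M)\to\mathbb Z/N$ is nonzero, the faces having an edge $e$ with $\psi(e)\ne0$ form a connected subgraph of the dual graph.*

*Proof.* All the faces around such an edge lie in one component. Keep the values of $\psi$ on the edges belonging to one component, and set the others to zero. This gives a nonzero cocycle. Two components would therefore give two nonzero subgroups of $\mathrm{Hom}(H_1(M),\mathbb Z/N)\cong\mathbb Z/\ell^k$ with trivial intersection, which is impossible. ∎

The four vertices of each tetrahedron have *heights* in $\mathbb Z/N$, defined up to a common constant, whose differences are the values of $\varphi$ on its edges.

Fix $j$, and place a vertex of height $h$ at $jh/N\in\mathbb R/\mathbb Z$. No two such points are antipodal, since $N$ is odd. Define *levels* as follows:

- for an edge $e$, $\lambda(e)$ is the distance between its two points;
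- for a face $t$, $\lambda(t)$ is half the sum of the levels of its three edges;
- for a tetrahedron $v$, $\lambda(v)$ is the largest level of its faces.

If the three points of $t$ lie in a half-circle, $\lambda(t)$ is its largest edge level. Otherwise $\lambda(t)=\frac12$, and we call $t$ *marked*.

Put $\delta(v)=\sum_{t\subset v}(\lambda(v)-\lambda(t))$. Tetrahedra are of two kinds.

**(A)** The four points lie in a half-circle, with consecutive gaps $g_1,g_2,g_3$. The face levels are $g_1+g_2$, $g_2+g_3$, and $g_1+g_2+g_3$ twice. Thus $\delta=g_1+g_3$. Pairs of opposite edges have level sums $g_1+g_3$ and, twice, $g_1+2g_2+g_3$.

**(B)** The four cyclic gaps are all less than $\frac12$. Number them so that $g_1+g_2$ and $g_2+g_3$ are less than $\frac12$. The face levels are $g_1+g_2$, $g_2+g_3$, $\frac12$, $\frac12$. Thus $\delta=g_4-g_2$. Pairs of opposite edges have level sums $g_1+g_3$, $g_2+g_4$ and $1-\delta$.

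In both cases the largest face level occurs at least twice. Moreover, if opposite edges have levels $\alpha$ and $\beta$, then
$$\delta(v)\le\alpha+\beta\le1-\delta(v).\tag{1}$$

Choose $w$ uniformly in $(0,\frac12)$, independently of $j$. From now on $\mathbb E$ averages over both, and $\mathbb E_w$ over $w$ alone. Call a face *big* if $\lambda(t)>w$, and *small* otherwise. Let $b$ be the number of components of the subgraph formed by the big faces, not counting isolated nodes.

## 5. Building a knot

**Proposition 8.** *For every $j$,*
$$D(x_j)\le B_j:=\sum_t\lambda(t)-\sum_v\lambda(v)-\sum_e\lambda(e)+\mathbb E_wb.$$

*Proof.* Both sides vanish for $j=0$, so assume $j\ne0$. By a *folded surface* we mean a compact 2-complex in $M$ that is a co-oriented surface away from a link $K$. Along $K$ it has $N$ sheets, all co-oriented in the same sense around $K$. This orients $K$.

*Step 1: a folded surface.* Map each tetrahedron affinely to $\mathbb C$, sending a vertex of height $h$ to $e^{2\pi ijh/N}$. These maps $f$ agree across faces up to $N$-th roots of unity, and form a section of the flat line bundle. Its zero set is a link $K$ dual to $\pm x_j$. Let $F$ be the preimage of the $N$ rays whose angles are the odd multiples of $\pi/N$.

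The folded surface $F$ meets the simplices as follows:

- an edge, in $N\lambda(e)$ points;
- an unmarked face, in $N\lambda(t)$ disjoint arcs;
- a marked face, in $N$ arcs issuing from a point of $K$;
- a tetrahedron of kind (A), in $N\lambda(v)$ disjoint convex polygons;
- a tetrahedron of kind (B), in $N$ convex polygons having a segment of $K$ as a common side.

There are equally many marked faces and tetrahedra of kind (B), and $\chi(K)=0$. Hence
$$-\chi(F)/N=\sum_t\lambda(t)-\sum_v\lambda(v)-\sum_e\lambda(e).$$

*Step 2: small unknots.* In each tetrahedron of kind (A) with $m=N\lambda(v)>0$, take a segment crossing each of the $m$ polygons once. Remove a small disc around each crossing. Pinch the $m$ new boundary circles together into one unknot, and span it by $N-m$ discs with the opposite co-orientation. Add the unknot to $K$.

The result is a folded surface, and $\chi$ has increased by $N-2m$. Every polygon now meets $K$.

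*Step 3: bands.* By Lemma 7, the faces of positive level form a connected graph. Choose a spanning tree $\Gamma$ of this graph with the greatest total level. The marked faces form disjoint cycles, one for each original component of $K$. Their level exceeds all others, so $\Gamma$ contains all but one face of each such cycle.

Let $t\in\Gamma$ be unmarked, and put $m=N\lambda(t)$. The $m$ sheets through $t$ contain parallel paths joining the parts of $K$ in the two adjacent tetrahedra. To construct them, take a segment in $t$ crossing its $m$ arcs, and extend it into each adjacent tetrahedron as follows.

- In kind (A), join it to the segment of Step 2 by straight segments on which $\arg f$ is constant. Paths from different faces are disjoint outside the removed discs.
- In kind (B), cone it to a point of $K$. If both unmarked faces are used, cone both to the same point, and then slide the two feet apart along $K$. This is possible because the sheets common to the two cones are consecutive, and the two paths occur in the same order in each.

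Slit the $m$ sheets along these paths, and pinch the sides of the slits together into two arcs. This performs a band sum on $K$. Extend the other $N-m$ sheets across the band by $N-m$ parallel strips, co-oriented oppositely to the slit sheets. The result is again a folded surface, so the band sum is oriented. The Euler characteristic changes by $m-(N-m)$.

*Step 4: counting.* Since $\Gamma$ is a tree, the final link is a knot $K'$ homologous to the original $K$. Let $F'$ be the final surface. The tree has one more node than edges, and $1-2\lambda$ vanishes on marked faces and on tetrahedra of kind (B). Therefore
$$1-\frac{\chi(F')}N=-\frac{\chi(F)}N+2\sum_v\lambda(v)-2\sum_{t\in\Gamma}\lambda(t).$$

For each $w$, the big faces of $\Gamma$ form a spanning forest of the graph of all big faces, by maximality. Thus
$$b=\#\{v:\lambda(v)>w\}-\#\{t\in\Gamma:\lambda(t)>w\}.$$
Averaging over $w$ shows that $1-\chi(F')/N=B_j$.

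In the exterior of $K'$, the surface $F'$ has no closed component. Its boundary curves are coherent and run $N$ times along $K'$. The ratio $-\chi(F')/N$ is a weighted mean of the corresponding ratios for the components. Apply (F2) to a component with the least ratio. ∎

## 6. Cutting into indecomposable pieces

Call a tetrahedron *generic* if its four heights are distinct. For a generic $v$, let $P_v$ be its set of small faces, except that $P_v=\varnothing$ if all four are small. Then $|P_v|\le2$. For a pair $O$ of faces of $v$, with complementary pair $O'$, put
$$s_O=|P_v|\cdot\mathbf 1[P_v\subset O].$$
By Lemma 5, each face of $v$ has mean level $\frac38$, so it is small with probability $\frac14$.

**Lemma 9.** $\;\mathbb E(|P_v|+2s_O)\le1$ *and* $\;3\,\mathbb E(s_O+s_{O'})\le1$.

*Proof.* Let $e$ be the edge common to the faces of $O'$, and $o$ the edge common to those of $O$. Put $\theta=j\varphi(e)/N$, $\eta=j\varphi(o)/N$, $\alpha=\|\theta\|$ and $\beta=\|\eta\|$. By (1),
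$$\mathbb E_w|P_v|=2\delta(v)\le2\|\alpha+\beta\|.$$

Let $\mu$ be the smaller level in $O'$. Then $\mathbb E_ws_O=2\sum_{t\in O}(\mu-\lambda(t))_+$. We have $\sum_{O'}\lambda-\sum_O\lambda=\alpha-\beta$. If exactly one face of $O$ has level below $\mu$, the other has level at most $\max_{O'}\lambda$, because the largest level occurs twice. So in all cases
$$\mathbb E_ws_O\le2(\alpha-\beta)_+.$$

The numbers $\|\alpha+\beta\|$ and $|\alpha-\beta|$ are $\|\theta+\eta\|$ and $\|\theta-\eta\|$ in some order. Hence
$$\mathbb E_w(|P_v|+2s_O)\le2\|\theta+\eta\|+2\|\theta-\eta\|+2\|\theta\|-2\|\eta\|.$$
By Lemma 5, the right side has mean at most $1$.

For the second claim, $\mathbb E_w(s_O+s_{O'})\le2|\alpha-\beta|$. Direct expansion gives
$$|\alpha-\beta|=Q(\theta+\eta)+Q(\theta-\eta)-\tfrac12Q(2\theta)-\tfrac12Q(2\eta).$$
Since $2\varphi(e)$ and $2\varphi(o)$ are nonzero, this has mean at most $\frac16$. ∎

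Consider the abelian group with generators $[g]$, for $0\ne g\in\mathbb Z/N$, and relations $[-g]=-[g]$. It is free, since $N$ is odd. An oriented face with distinct heights $h_0,h_1,h_2$ has *boundary*
$$[h_1-h_0]+[h_2-h_1]+[h_0-h_2].$$
No two of these terms cancel, so the boundary determines the level of the face.

A *labelled graph* is a connected 4-regular multigraph whose nodes are oriented generic tetrahedra, and whose edges pair faces with opposite boundaries. It need not come from a manifold. The quantities $b$ and $P_v$ still make sense.

**Proposition 10.** *A labelled graph with $m\ge1$ nodes satisfies*
$$\mathbb E\Big(24b-3\sum_v|P_v|\Big)\le m+18.$$

*Proof.* For a set $X$ of nodes, let $\partial X$ be the set of graph edges leaving $X$. Its size is even. The boundaries of its faces, seen from $X$, sum to zero.

*No cut contains exactly one big face.* Send $[g]$ to the representative of $jg/N$ in $(-\frac12,\frac12)$. This sends marked faces to $\pm1$ and other faces to $0$. So a cut containing a marked face contains a second one. A big unmarked face has an edge of level greater than $w$. That term must cancel against a term from another face of the cut, which is then also big.

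*Two-edge cuts.* The two faces of such a cut have opposite boundaries. Cut them, and join the two loose ends on each side. This gives two smaller labelled graphs. By the previous paragraph, neither new edge is a bridge of the big subgraph. Hence
$$b=b_1+b_2-\mathbf 1[\text{the cut faces are big}],$$
and the sets $P_v$ are unchanged. The indicator has mean $\frac34$, so $\mathbb E(24b-3\sum|P_v|)-18$ is additive. By induction, we may assume there is no two-edge cut.

*One node.* Let $O$ and $O'$ be the pairs of faces forming its two loops, and let $i$ of its four faces be small. Then $24b-3|P_v|=24-6i+3(s_O+s_{O'})$. By Lemma 9, the mean is at most $19$.

*At least two nodes.* Now every cut has at least four edges, and there are no loops. Fix a root node. Call $X$ *tight* if it avoids the root, $|X|\ge2$ and $|\partial X|=4$. At most two edges of $\partial X$ then meet any one node of $X$. We use the standard inequality
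$$|\partial(X\cap Y)|+|\partial(X\cup Y)|\le|\partial X|+|\partial Y|.\tag{2}$$
We give each non-root node $v$ a random bonus $\gamma_v\ge0$.

*Case I: no two tight sets intersect in exactly $\{v\}$.* By (2), the tight sets containing $v$ are closed under intersection. Considering the smallest one, if there is any, we find a pair $O$ with the following property: for every tight $X\ni v$, the edges of $\partial X$ at $v$ lie in $O$. Put $\gamma_v=|P_v|+2s_O$.

*Case II: $A\cap A'=\{v\}$ for some tight $A,A'$.* Then $v$ has a pair $O$ of edges to $A\setminus v$ and a pair $O'$ to $A'\setminus v$. Each of these two sets has just two other outgoing edges. Since $|\partial(A\cup A')|\ge4$, no edge joins the two sets, and $|\partial(A\cup A')|=4$. Put $\gamma_v=3(s_O+s_{O'})$.

In Case II we claim the following for any $X$ that contains $v$ and avoids the root.

(∗) If $\partial X$ contains exactly one edge of $O$, or exactly one of $O'$, then $|\partial X|\ge6$. If it contains exactly one of each, then $|\partial X|\ge8$.

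By (2), we may replace $X$ by $X\cap(A\cup A')$. Put $Y=X\cap(A\setminus v)$, and count the edges of $\partial X$ with an end in $A\setminus v$. If $Y$ is empty, there are two. Otherwise $|\partial Y|\ge4$, and every edge of $\partial Y$ that does not end at $v$ counts. So there are always at least two. There are at least $3+1$ if exactly one edge of $O$ lies in $\partial X$. The same holds for $A'\setminus v$, and the two counts are disjoint. This proves (∗).

Now let $X$ be a component counted by $b$. Put $\pi(X)=\sum_{v\in X}|P_v|$. This equals $|\partial X|$ plus twice the number of small edges with both ends in $X$. If $X$ avoids the root, we claim that
$$24-3\pi(X)\le\sum_{v\in X}\gamma_v.$$

- If $\pi(X)\ge8$, this is clear.
- If $\pi(X)=6$, then by (∗) no Case II node has one small edge in each of $O$ and $O'$. So $\gamma_v\ge|P_v|$ throughout $X$, and the sum is at least $6$.
- If $\pi(X)=4$, then $X$ is tight and has no small internal edge. So $\gamma_v=3|P_v|$ throughout $X$, and the sum is $12$.

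Finally, let the root have $i$ small edges. If $i\le2$, its component has $\pi\ge2i$. If $i=4$, the root is isolated. In either case its contribution to $24b-3\sum|P_v|$ is at most $24-6i$, which has mean $18$. Each bonus has mean at most $1$ by Lemma 9. ∎

## 7. Averaging

Return to $\mathcal T$. The following notions depend on $\varphi$ but not on $j$.

An edge is *null* if $\varphi(e)=0$. Let $e_0$ be the number of null edges. A face is *full* if it has three distinct heights, and *thin* if it has exactly two. Classify tetrahedra by the multiplicities of their heights: $1111$ (generic), $211$ (a *hinge*), $22$, $31$ and $4$ (*null*). Let $n_{1111},\dots,n_4$ be their numbers.

A hinge has one null edge, two thin faces, and two full faces with opposite boundaries. A *cluster* is a component of the graph of full faces. Its nodes are generic tetrahedra and hinges. Let $\kappa$ be the number of clusters.

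**Proposition 11.**
$$24\,\mathbb EB_j\le4n+12+6e_0+6(\kappa-1)-(4n_{211}+4n_{22}+7n_{31}+10n_4).$$

*Proof.* Let $b_C$ be the quantity $b$ computed within a cluster $C$. Suppressing the hinges turns $C$ into a labelled graph or a circle. For a circle, $24\,\mathbb Eb_C=18$. So Proposition 10 gives
$$\mathbb E\Big(24\sum_Cb_C-3\sum_{v\text{ generic}}|P_v|\Big)\le n_{1111}+18\kappa.\tag{3}$$

Group the thin faces into *regions*, putting two in the same region whenever they lie in a common tetrahedron of type $22$ or $31$. All faces of a region have the same level, so each region is big with probability $\frac12$.

Join a region to a cluster if it contains a face of a hinge of that cluster. This bipartite graph is connected by Lemma 7. Choose a spanning tree of it. If a thin face of a hinge is big, so are its full faces. Each tree edge at a big region therefore merges two components, and
$$b\le\sum_Cb_C+\sum_{R\text{ big}}(1-\deg R),$$
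where degrees are taken in the tree. Thus
$$\mathbb Eb\le\sum_C\mathbb Eb_C-\tfrac12(\kappa-1).\tag{4}$$

By Lemma 5, the mean of $\frac12\sum_{t\subset v}\lambda(t)-\lambda(v)$ is $\frac38-\frac18\mathbb E|P_v|$ for generic $v$. For the types $211$, $22$, $31$ and $4$ it is $\frac14$, $\frac14$, $\frac18$ and $0$. Also $\mathbb E\sum_e\lambda(e)=\frac14(n+1-e_0)$. Combining these values with (3) and (4) gives
$$24\,\mathbb EB_j\le4n_{1111}-3n_{31}-6n_4+6e_0+6\kappa+6,$$
which is the stated bound. ∎

## 8. Null edges

Among the minimal triangulations of $M$, choose $\mathcal T$ with $e_0$ least and, subject to that, with $\kappa$ least. By Propositions 8 and 11, the following completes the proof of Theorem 4.

**Proposition 12.** $\;6e_0+6(\kappa-1)\le4n_{211}+4n_{22}+7n_{31}+10n_4$.

### Null edges of low degree

A *corner* of an edge is an occurrence of it in a tetrahedron. Around a null edge of degree $d$, give both ends height $0$. Let $y_1,\dots,y_d$ be the heights of the third vertices of the successive faces. The corners then have heights $(0,0,y_i,y_{i+1})$.

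Suppose a tetrahedron is glued to itself. Since there is no edge of degree one, the gluing is $012\to123$ for a suitable numbering. The heights are then $0,g,2g,3g$. As $\ell\ge5$, the tetrahedron is generic or null.

*Degree three.* A null edge of degree three cannot lie in three distinct tetrahedra, since a 3–2 move would reduce $n$. So it lies in the self-glued face of a null tetrahedron. The other two faces of that tetrahedron are not glued together, since $\varphi\neq0$. It follows that the edge is $02=13$, and that its third corner lies in a second tetrahedron glued to both of those faces. The second tetrahedron is also null.

Call $01=12=23$ the *companion* of this edge. The companion has three corners in the first tetrahedron and at least two in the second.

*Degree four.* Let a null edge of degree four have a hinge corner $(0,0,y_1,y_2)$.

If its four tetrahedra are distinct, then $y_3=y_1$ and $y_4=y_2$, since otherwise a 4–4 move would reduce $e_0$. We call such an edge *octahedral*.

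Otherwise some tetrahedron repeats. A hinge cannot repeat, and consecutive corners can lie in the same tetrahedron only if it is null. So the two corners next to the hinge lie in one tetrahedron. This cannot have type $31$, because $y_1\ne y_2$. It therefore has type $22$, and the remaining corner is a second hinge. We call such an edge a *tie*.

### Blocks

Add to the graph of full faces the four faces around each tie, together with their tetrahedron of type $22$. Call the resulting components *blocks*. Then
$$\kappa\le\#\text{blocks}+\#\text{ties}.\tag{5}$$

A hinge is *free* if its null edge is not a tie. Transporting heights across the faces of a block or cluster $A$ defines a holonomy homomorphism from $H_1$ of the graph $A$ to $\mathbb Z/N$. Call $A$ *flat* if this homomorphism is zero.

A block containing a tie is not flat. Indeed, one can pass from a hinge into the tetrahedron of type $22$ at one copy of the tie and return at the other, and the two copies have different heights. So flat blocks are clusters.

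**Lemma 13.** *In any minimal triangulation of $M$, a flat cluster has at least three hinges.*

*Proof.* Choose heights consistently on the cluster. Every height occurs on a thin face of one of its hinges. Otherwise the link triangles of the vertices of that height would form a closed proper subsurface of the connected vertex link.

Take a thin face of a hinge, and follow one of its non-null edges around through full faces. We arrive at a thin face of a hinge with the same two heights. This is not the starting face of the starting hinge, since that face would then be a cone.

A hinge with heights $(u,u,x,y)$ has thin faces with heights $\{u,x\}$ and $\{u,y\}$. So if there are at most two hinges, there are exactly two, and they have the same heights. Only three heights then occur, so the cluster has no generic tetrahedron. The edge with heights $\{x,y\}$ has degree at most two, contradicting (F1). ∎

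**Lemma 14.** *All but at most one of the non-flat blocks can be matched to distinct null edges, each block to the null edge of one of its free hinges.*

*Proof.* Let $A$ be a non-flat block. Compose its holonomy with a surjection from the image onto $\mathbb F_\ell$, and represent the result by a cochain on the graph $A$. Regard this cochain as an $\mathbb F_\ell$-valued 2-chain $\sigma_A$ on the faces of $A$. The coefficient of an edge $e$ in $\partial\sigma_A$ is the sum of the cochain along the parts of the dual loop around $e$ that lie in $A$.

This coefficient vanishes if the whole loop lies in $A$, and in particular if $e$ is a tie. No other null edge lies in a face of $A$.

The remaining loops meet $A$ in arcs that end at thin faces of free hinges. At each such face, join the two arcs belonging to its two non-null edges. The arcs then chain into closed walks in $A$.

Orient the edges $f_1,\dots,f_m$ followed by one such walk so that they have the same value of $\varphi$. This is unambiguous because $N$ is odd. The connecting thin faces have boundaries $\pm(f_i-f_{i+1})$ modulo null edges, and the walk turns in the same sense around every $f_i$.

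The heights of the ends of these edges stay constant along the walk, so the walk has zero holonomy. Its contribution $\sum s_if_i$ to $\partial\sigma_A$ therefore has $\sum s_i=0$. We can cancel this contribution by adding multiples of the connecting thin faces to $\sigma_A$. After doing so for every walk, $\partial\sigma_A$ is supported on the null edges of the free hinges of $A$.

The added faces are not edges of any block. So $\sigma_A$ has nonzero intersection number with some loop in $A$, and zero with every loop in any other block. Consequently, any nontrivial linear combination of the $\sigma_A$ that is a cycle is nonzero in $H_2(M;\mathbb F_\ell)\cong\mathbb F_\ell$.

The space of linear relations among the $\partial\sigma_A$ thus has dimension at most one. Hence any $m$ non-flat blocks have at least $m-1$ null edges available. The deficiency form of Hall's theorem gives the matching. ∎

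### Proof of Proposition 12

Distribute the right side of the inequality equally among the corners of null edges in each tetrahedron.

| Type of tetrahedron | $211$ | $22$ | $31$ | $4$ |
|---|---|---|---|---|
| Value of each null corner | $4$ | $2$ | $7/3$ | $5/3$ |

Make two adjustments.

- Each flat block takes $6$, in equal shares from its hinges. If it has $h$ hinges, each keeps $4-6/h$, which is at least $2$ by Lemma 13.
- Each null edge of degree three takes $\frac13$ from each of the three corners of its companion in the self-glued tetrahedron.

Each null edge now collects the values of its corners. By (5) and Lemma 14, it suffices to show that ties and matched edges collect at least $12$, and that all other null edges collect at least $6$.

An edge of degree three collects $5+1$. A companion collects at least $5\cdot\frac43$. Any other null edge collects at least $4\cdot\frac53$. A tie collects $4+2+4+2$.

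Now consider a matched edge. It has a hinge corner $v_1$ in a non-flat block, worth $4$, so its degree is at least four. If it has a corner in a null tetrahedron, it also has at least two corners of type $31$.

- If it is a companion, it collects at least $4+\frac{14}3+3\cdot\frac43>12$.
- If it is not a companion and has degree at least five, it collects at least $4+4\cdot2=12$ or $4+\frac{14}3+2\cdot\frac53=12$.

Since a matched edge is not a tie, only the octahedral case remains. Let $v_1,v_2,v_3,v_4$ be its hinges in cyclic order. If a second one lies in a non-flat block, the edge collects at least $4+4+2+2$. So assume that $v_2,v_3,v_4$ lie in flat blocks.

The octahedron has poles of height $0$ and equatorial heights $x,y,x,y$. Each $v_i$ has an upper and a lower full face. One of the two 4–4 moves replaces the $v_i$ by four new hinges, which join respectively:

- the upper faces of $v_1,v_2$;
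- the lower faces of $v_1,v_2$;
- the upper faces of $v_3,v_4$;
- the lower faces of $v_3,v_4$.

The new triangulation $\mathcal T'$ has the same $n$ and $e_0$, so it has at least $\kappa$ clusters.

Clusters have even degrees and hence no bridges. So rejoining the faces at two hinges in different clusters merges those clusters. This happens at $v_1,v_2$. The rejoining at $v_3,v_4$ must therefore split a cluster. Thus $v_3$ and $v_4$ lie in one flat cluster $C$ of $\mathcal T$, and deleting them cuts $C$ into two parts. One part joins their upper faces, and the other joins their lower faces. A part may consist of a single face.

We claim that a part not containing $v_2$ contains at least two hinges. Together with the new hinge at its ends, such a part is a cluster of $\mathcal T'$. By Lemma 13, it suffices to show that this cluster is flat.

Use consistent heights on $C$. The two end faces of the part have height sets $\{0,x,y\}+s$ and $\{0,x,y\}+s'$. For any two distinct heights, each tetrahedron of the part has an even number of full faces containing both. By parity, the two end faces have the same height set. Summing its elements gives $3s=3s'$, so $s=s'$. The heights therefore extend over the new hinge, which proves the claim.

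If $v_2\in C$, then $C$ has at least five hinges, and the edge collects at least $4+3(4-\frac65)>12$. If $v_2\notin C$, then $C$ has at least six hinges, and the edge collects at least $4+2+3+3=12$.

This proves Proposition 12, and with it Theorem 4. ∎
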